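# Bi-Lipschitz embeddings and almost isometric coordinates under a lower Ricci bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a ball with lower bounds on Ricci curvature and volume embeds bi-Lipschitzly in a Euclidean space, with dimension and distortion controlled by these bounds. This proves a conjecture of Eriksson-Bique. The result holds for all noncollapsed RCD spaces, singular sets included. We also prove that balls of almost maximal volume carry coordinates of distortion $1+\varepsilon$, so that noncollapsed Gromov–Hausdorff convergence to a closed manifold is Lipschitz convergence. Without a volume bound, embedding can fail even for a Hilbert space target.

## 1. Results

Jones, Maggioni and Schul [JMS] built bi-Lipschitz coordinates from heat kernels and eigenfunctions, seeking constants that depend only on natural geometric quantities. Their constants depend on a Hölder norm of the metric in a chart given in advance. Here we assume only lower bounds on Ricci curvature and volume.

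Throughout, $n\ge2$ and $X$ is a noncollapsed $\mathrm{RCD}(-\kappa,n)$ space with measure $\mathfrak m=\mathcal H^n$ [DG2]. Examples are complete $n$-manifolds with $\mathrm{Ric}\ge-\kappa$ and their noncollapsed limits. The results are new already for manifolds. Subsets carry the ambient distance, and the distortion of a map $F$ is $\mathrm{Lip}(F)\,\mathrm{Lip}(F^{-1})$.

**Theorem A.** *Suppose $\mathfrak m(B_1(p))\ge v>0$, and put $H=\log(2+1/v)$. Then $B_1(p)$ embeds in $\mathbb R^N$ with $N\le C(n,\kappa)H$ and distortion at most $C(n,\kappa)\sqrt H$.*

After rescaling, this proves Conjecture 1.11 of [EB]. It also shows that a complete manifold with $\mathrm{Ric}\ge0$ and Euclidean volume growth embeds globally.

**Theorem B.** *For every $\varepsilon>0$ there is $\delta_0=\delta_0(n,\varepsilon)>0$ with the following property. If $\kappa r^2\le\delta_0$ and $\mathfrak m(B_r(p))\ge(1-\delta_0)\omega_nr^n$, then $B_{\delta_0r}(p)$ is $(1+\varepsilon)$-bi-Lipschitz to an open subset of $\mathbb R^n$.*

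**Corollary.** *Suppose noncollapsed $\mathrm{RCD}(-\kappa,n)$ spaces $X_i$ converge in the Gromov–Hausdorff sense to a closed Riemannian $n$-manifold $M$. Then for large $i$ there are homeomorphisms $M\to X_i$ whose bi-Lipschitz constants tend to $1$.*

**Theorem C.** *There is a complete manifold with $\mathrm{Ric}>0$ that has no bi-Lipschitz embedding into Hilbert space.*

This answers Question 13 of [Z] negatively.

### Previous results

Uniform Euclidean embeddings were known under two-sided sectional curvature bounds [EB] and under lower sectional curvature bounds [Z]. Portegies [P] obtained heat kernel embeddings assuming lower bounds on Ricci curvature and injectivity radius. Under Ricci and volume bounds alone, Colding and Naber [CN] embedded bounded subsets of the almost Euclidean part of a limit space, with no bound on the target dimension.

Almost Euclidean balls have bi-Hölder charts [CC2, CJN, KM]. The recent preprint [O] gives bi-Lipschitz charts near every regular point, with a constant $L_n$ depending on the dimension. It does not give distortion near $1$ or treat general singular points.

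### Method

The maps of [JMS] cannot work in this generality. At the tip of a two-dimensional cone of angle less than $2\pi$, harmonic functions, eigenfunctions and heat kernels all have zero gradient (see also [HS]). We therefore add a correction at every scale, built from harmonic functions of almost linear growth. One formula, (10) below, proves both Theorems A and B, with different choices of coefficients.

Poisson replacement of the squared distance comes from [CC1], and summable pinching and spectral gaps on cones come from [CJN]. Compensating degeneration by the Bochner measure, and a version of Lemma 6 for almost Euclidean balls, appear in [O]. We use no result of [O]. Adding orthogonal corrections goes back to Nash and Assouad. The main new difficulty is that the approximating cones, and the number of lines they split off, can change arbitrarily often as the scale decreases.

## 2. Preliminaries

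Constants $C,c$ and $O(\cdot)$ depend only on $n$, unless a subscript shows otherwise. We may assume $\kappa>0$. We write $\operatorname{avg}_B$ for the mean over $B$, $G(f)=G(f,f)$ for a bilinear form $G$, and $\rho_x=d(x,\cdot)^2/2$. We use the following standard facts at scales where $\kappa r^2$ is bounded.

**(F1)** The Bishop–Gromov and Poincaré inequalities hold, and there are cutoff functions with bounded Laplacian [MN]. The Laplacian $\Delta\rho_x$ is a measure bounded above by $(n+C\kappa\rho_x)\mathfrak m$ [G1]. If $\Delta f$ is constant on $B_r$, then on any fixed smaller concentric ball $|\nabla f|\le C(r^{-1}\operatorname{avg}_{B_r}|f|+r|\Delta f|)$ [J].

**(F2)** If $f,h$ have constant Laplacians, then $\langle\nabla f,\nabla h\rangle\in W^{1,2}_{\rm loc}$ and
$$\gamma(f,h)=\tfrac12\Delta\langle\nabla f,\nabla h\rangle+\big(\kappa\langle\nabla f,\nabla h\rangle-\tfrac1n\Delta f\,\Delta h\big)\mathfrak m$$
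is a measure. It satisfies $\gamma(f)\ge|\mathrm{Hess}f-\frac{\Delta f}{n}g|^2\mathfrak m\geq 0$ [G2, Ha, ZZ].

**(F3)** Pointed RCD spaces with normalized measures form a compact class. Along a convergent sequence, harmonic functions of bounded energy subconverge modulo constants, weakly on their domain and strongly in $W^{1,2}$ on smaller balls. Every harmonic function on the limit arises in this way on smaller balls [AH].

**(F4)** An $\mathrm{RCD}(0,n)$ space in which $\mathfrak m(B_s(o))/s^n$ is constant is a metric measure cone [DG1]. On such a cone, harmonic functions expand in orthogonal homogeneous modes of degrees $1+\alpha_i\ge1$ [Hu], and
$$\operatorname{avg}_{B_s(o)}|\nabla h|^2=\sum c_i^2s^{2\alpha_i}.$$
By (F1) and doubling, at most $m=m(n)$ of the $\alpha_i$ are $\le1$.

**(F5)** If $\Delta b=n$ on $B_{32}$, then by [D, Theorem 3.22 and Proposition 3.23],
$$\operatorname{avg}_{y,z\in B_2}\big|\langle\nabla b,\nabla d_z\rangle(y)+\langle\nabla b,\nabla d_y\rangle(z)-d(y,z)\big|\le C\operatorname{avg}_{B_8}|\mathrm{Hess}\,b-g|.$$

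### Pinching

Fix $\tau=10^{-3}/(m+1)$ and $\sigma=\tau/10$. Let $v_\kappa(r)$ be the volume of the model ball. The function
$$\Theta_x(r)=\log\big(v_\kappa(r)/\mathfrak m(B_r(x))\big)$$
is nonnegative, continuous and nondecreasing. Put $\mu_x=\Delta\rho_x-n\mathfrak m$ and
$$W_x(r)=\min\Big\{1,\ \kappa r^2+\frac{|\mu_x|(B_r(x))}{\mathfrak m(B_r(x))}\Big\},\qquad w_x(r)=\int_0^\infty\min\Big(\frac sr,\frac rs\Big)^{\sigma}W_x(s)\frac{ds}s .$$
Then $W_x(r)\le Cw_x(r)$, and $w_x(L^{\pm1}r)\le L^\sigma w_x(r)$ for $L\ge1$. For almost every $r$ we have $\Delta\rho_x(B_r)=r\frac d{dr}\mathfrak m(B_r)$. With Laplacian comparison this gives
$$\int_s^RW_x(r)\frac{dr}r\le\Theta_x(R)-\Theta_x(s)+C\kappa R^2.\tag{1}$$

In the rest of this section, balls are centered at $x$ and $w_x(r)$ is small. In particular, balls of radius comparable to $r$ are not all of $X$.

If $\Delta\bar q=k$ is constant and $q-\bar q\in W_0^{1,2}(B_r)$, then
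$$\operatorname{avg}_{B_r}\big(|q-\bar q|+r|\nabla(q-\bar q)|\big)\le Cr^2\,\frac{|\Delta q-k\mathfrak m|(B_r)}{\mathfrak m(B_r)}.\tag{2}$$
To see this, test against the Dirichlet solution of $\Delta\zeta=\operatorname{div}Y$ with $|Y|\le1$. Stampacchia's estimate gives $|\zeta|\le Cr$, which bounds the gradient term. Poincaré's inequality bounds the other term.

Rescale to $r=1$, and let $b_x$ solve $\Delta b_x=n$ on $B_{32}$ with the boundary values of $\rho_x$. Then
$$\operatorname{avg}_{B_{32}}\big(|b_x-\rho_x|+|\nabla(b_x-\rho_x)|\big)+\frac{\gamma(b_x)(B_8)}{\mathfrak m(B_8)}\le Cw_x(1).\tag{3}$$
The first term is bounded by (2). Since $|\nabla\rho_x|^2=2\rho_x$, it follows that $\operatorname{avg}_{B_{16}}\big|\frac12|\nabla b_x|^2-b_x\big|\le Cw_x(1)$. Now test $\gamma(b_x)=\Delta(\frac12|\nabla b_x|^2-b_x)+\kappa|\nabla b_x|^2\mathfrak m$ against a cutoff.

### Radial averages

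Fix a smooth nonincreasing function $\theta$ on $[0,\infty)$, supported in $[0,2)$, with $\psi=-\theta'>0$ on $[0,1]$. Write
$$\partial q=\partial_xq=\langle\nabla\rho_x,\nabla q\rangle,\qquad \|f\|_r=\|f\|_{x,r}=\operatorname*{ess\,sup}_{B_r(x)}|\nabla f|.$$
With $Z_r=\int\psi(\rho_x/r^2)\,d\mathfrak m$, define
$$M_rq=Z_r^{-1}\int q\,\psi(\rho_x/r^2)\,d\mathfrak m.$$
For harmonic $f,h$ define
$$G_r(f,h)=M_r\langle\nabla f,\nabla h\rangle,\qquad A_r(f,h)=r^2Z_r^{-1}\int\theta(\rho_x/r^2)\,d\gamma(f,h).$$
Both forms are nonnegative. We have $c\|f\|_r^2\le G_r(f)\le\|f\|_{2r}^2$, and $A_r\le CA_s$ for $2r\le s\le4r$.

For a function $\chi(t)$ put $\mathcal D\chi=n\chi+2t\chi'$. At scale $1$, for smooth $\chi$ supported in $[0,2)$ and bounded $q\in W^{1,2}$, integration by parts gives
$$\int\chi(\rho_x)\,\partial q=-\int q\,(\mathcal D\chi)(\rho_x)+O_\chi\big(|\mu_x|(B_2)\sup|q|\big).\tag{4}$$
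Consequently
$$r\tfrac d{dr}M_rq=M_r\partial q+O\big(w_x(r)\sup_{B_{2r}}|q|\big).\tag{5}$$
When $\Delta q$ is a measure, we also have $M_r\partial q=r^2Z_r^{-1}\int\theta(\rho_x/r^2)\,d\Delta q$. For harmonic $f$ we obtain $A_r(f)\le C\|f\|_{2r}^2$ and
$$M_r\partial f=0,\qquad |M_rf-f(x)|\le Crw_x(r)\|f\|_{2r},\tag{6}$$
$$r\tfrac d{dr}G_r(f)=2A_r(f)+O\big(w_x(r)\|f\|_{2r}^2\big).\tag{7}$$

The next lemma says that $\partial-1$ nearly preserves harmonicity and represents the form $A$.

**Lemma 1.** *Let $f$ be harmonic on $B_{16r}$, and put*
$$\epsilon_r=\sqrt{w_x(r)A_{8r}(f)}+w_x(r)\|f\|_{16r}.$$
*There is a harmonic $\tilde f$ on $B_{4r}$, with $\|\tilde f\|_{3r}\le C\|f\|_{16r}$, such that for all harmonic $h$ on $B_{2r}$,*
$$\operatorname{avg}_{B_{4r}}|\partial f-f-\tilde f|\le Cr\epsilon_r,\qquad |A_r(f,h)-G_r(\tilde f,h)|\le C\epsilon_r\|h\|_{2r}.$$

*Proof.* Take $r=1$, $f(x)=h(x)=0$ and $\|h\|_2\le1$. By (3) and Cauchy–Schwarz for $\gamma$, the function $q=\langle\nabla b_x,\nabla f\rangle-f$ satisfies $|\Delta q|(B_8)\le C\epsilon_1\mathfrak m(B_8)$. Let $\tilde f$ be its harmonic replacement on $B_6$. The first two bounds follow from (2), (3) and (F1).

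Put $\mathcal L\chi=\mathcal D(\chi')$. Harmonicity gives $\int\chi(\rho_x)(f\partial h-h\partial f)=0$. Up to errors $O(\epsilon_1Z_1)$, repeated use of (4) gives
$$Z_1A_1(f,h)=\tfrac14\int fh\,\mathcal L^2\theta,$$
$$Z_1G_1(\tilde f,h)=\tfrac12\int\big(\tfrac12\partial(fh)-fh\big)\mathcal L\psi=-\tfrac14\int fh\,(\mathcal D+2)\mathcal L\psi.$$
The right sides agree, because $\mathcal L^2\theta=\mathcal D(\mathcal D+2)\theta''=(\mathcal D+2)\mathcal L\theta'$. ∎

## 3. Slowly growing harmonic functions

We first show that the approximating cone stays the same over a long range of scales.

**Lemma 2.** *Let $x_k\in X_k$ and $w_{x_k}(1)\le w_k\to0$. After passing to a subsequence, there is one cone to which $(X_k,s_k^{-1}d,x_k)$ converges for every choice of $1\le s_k\le w_k^{-5/\tau}$.*

*Proof.* In this range $w_{x_k}(s)\le w_k^{1/2}$, so all limits are cones by (F4). Let $\nu_s$ be the probability measure defining $M_s$. For a smooth function $\Phi$, and with $y_0=x_k$, put
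$$I(s)=\int\Phi\big((d(y_i,y_j)/s)_{0\le i<j\le l}\big)\,d\nu_s(y_1)\cdots d\nu_s(y_l).$$
Apply (5) in each variable. The terms involving $d(x_k,y_i)$ cancel, because $\partial d_{x_k}=d_{x_k}$. The others are controlled by (F5), (F2) and (3). We get $|sI'(s)|\le C_\Phi w_{x_k}(s)^{1/2}$.

Hence the oscillation of $I$ on the whole range is at most $C_\Phi w_k^{1/4}\log(1/w_k)\to0$, and all limit cones have the same moments. Apply Gromov's reconstruction theorem [Gr, §3½.5] to $\nu_1$ plus an atom at the vertex. It shows that the unit balls of these cones are isomorphic, and hence so are the cones. ∎

Let $U$ be a space of harmonic functions modulo constants on $B_R(x)$, with $\dim U\le m$. Call $U$ **$\beta$-slow at $x$ on $[r,R]$** if, for all $r\le s\le S\le R$:

- **(S1)** $\|f\|_S\le C_0(S/s)^\beta\|f\|_s$ for every $f\in U$;
- **(S2)** $\operatorname{dist}_s(h,U)\le C_0(s/S)^{\beta+\tau}\|h\|_S$ for every harmonic $h$ on $B_S(x)$.

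Here $\operatorname{dist}_s$ refers to $\|\cdot\|_s$, and $C_0=C_0(n)$ is fixed by the next proof. Put $I^-=[0.02,0.04]$ and $I^+=[0.06,0.08]$.

A **frame** is a quadruple $(U,x,r,w)$ such that $w_x(r)\le w\le w_*$ and $U$ is $\beta$-slow at $x$ on $[r,rw^{-2/\tau}]$, for some $\beta\in I^-\cup I^+$. The constant $w_*=w_*(n)$ is small.

**Lemma 3.** *(a) Let $w_x(r)\le w\le w_*$. For each of $I^\pm$ there are $\beta\in I^\pm$ and a space $U$ such that $(U,y,R,w')$ is a frame with exponent $\beta$ whenever*
$$r\le R\le r/w,\qquad d(x,y)\le R/2,\qquad\max\{w,w_y(R)\}\le w'\le w_*.$$

*(b) Let $(X_k,p_k)\to\mathbb R^n$ with $\kappa_k\to0$, and fix $R\ge4$. For large $k$ there is an $n$-dimensional space $U$ that is $0.02$-slow on $(0,R]$ at every $y\in B_1(p_k)$. On $U$ we have $A_s\le o(1)G_s$, uniformly in such centers $y$ and in $s\le1$.*

*Proof.* (a) Take $r=1$ and argue along a sequence with $w\to0$, as in Lemma 2. Choose $\beta\in I^\pm$ so that $[\beta,\beta+2\tau]$ contains no $\alpha_i$ of the limit cone. Let $U_\infty$ be the span of the modes with $\alpha_i<\beta$.

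Let $T$ be the largest power of $2$ below $w^{-5/\tau}$. By (F3), choose $U$ on $B_{8T}$ converging to $U_\infty$ after rescaling by $T$. Write $|h|_s^2=\operatorname{avg}_{B_s}|\nabla h|^2$.

We claim that eventually $|f|_{2s}\le2^\beta|f|_s$ for all $f\in U$ and all dyadic $s\in[\frac14,2T]$. This holds for $s=2T$. At a largest failing $s$, rescale by $2s$ and pass to a limit. We obtain a nonzero harmonic function on the cone with
$$\sum c_i^2\,\big(4^{\alpha_i-\beta}+4^{\beta-\alpha_i}-2\big)\le0.$$
This is impossible, since no $\alpha_i$ equals $\beta$.

Along any sequence of these scales, the rescalings of $U$ converge to the full span of the low modes. This is clear if $T/s$ stays bounded. If $T/s\to\infty$, the claim shows that the limit consists of low modes and has dimension $\dim U_\infty$, and by Lemma 2 the cone is the same.

It follows that eventually, for all dyadic $s\in[\frac14,T]$ and all harmonic $h$ on $B_{2s}$,
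$$\inf_{f\in U}|h-f|_s\le2^{-\beta-\tau}\inf_{f\in U}|h-f|_{2s}.$$
Indeed, unit vectors orthogonal to $U$ for $|\cdot|_{2s}$ converge to sums of modes with $\alpha_i>\beta+2\tau$.

Iterating these two inequalities and using (F1) gives (S1) and (S2) at $x$ on $[\frac12,T/4]$. They transfer to $y$ because $B_{s/2}(x)\subset B_s(y)\subset B_{2s}(x)$ for $s\ge R$.

(b) By volume convergence, Bishop–Gromov and volume rigidity [DG2], all rescalings at these centers and scales converge to $\mathbb R^n$. Choose $U$ converging to the linear functions on $B_{100R}(p_k)$, and repeat the argument with varying centers. Every rescaled limit of $U$ consists of linear functions. The last assertion follows from $A_1(f)=\frac1{2Z_1}\int|\nabla f|^2\mathcal L\theta+o(1)\|f\|_2^2$. ∎

Given a frame, put $G=G_r$ and $\hat A=A_r+wG_r$. Let $\pi$ be the $G$-orthogonal projection onto $U$. Choose a $G$-orthonormal basis $(f_i)$ of $U$ that diagonalizes $A_r$, with eigenvalues $t_i\in[0,C]$. For a linear functional $e$ on $U$ define
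$$|e|^2=\sum_i e(f_i)^2,\qquad a(e)=\sum_i(t_i+w)\,e(f_i)^2.$$
If $e=G(h,\cdot)$ with $h\in U$, these equal $G(h)$ and $\hat A(h)$.

Part (a) below is the key estimate. It says that the Bochner energy of a slow function at one scale controls its Bochner energy at larger scales.

**Proposition 4.** *In any frame:*

*(a) For $f\in U$ and $1\le L\le10/w$,*
$$A_{Lr}(f)+\operatorname{avg}_{B_{Lr}}\big||\nabla f|^2-G(f)\big|\le CL^{3\beta}\hat A(f).$$

*(b) For harmonic $h$ on $B_{2r}$, we have $\hat A(\pi h)\le C\big(A_r(h)+w\|h\|_{2r}^2\big)$.*

*(c) There are constants $k_i$ with $\operatorname{avg}_{B_{3r}}|\partial f_i-(1+t_i)f_i-k_i|\le Cr\sqrt w$.*

*Proof.* Take $r=1$ and $T=w^{-2/\tau}$. First let $f=f_i$ and $t=t_i$. Put
$$\bar A=w+\sup_{1\le L\le T/2}L^{-2\beta-\tau}A_L(f),\qquad\eta=\sqrt{w\bar A},\qquad\beta'=\beta+0.6\tau.$$
For dyadic $1\le L\le T/16$, apply Lemma 1 at scale $L$ and set $h_L=\tilde f-tf$. We have $\epsilon_L\le C\eta L^{\beta'}$, so (F1) gives
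$$\|h_L-h_{2L}\|_{3L}\le C\eta L^{\beta'}.$$
At the largest such $L$, we have $\|h_L\|_{3L}\le CL^\beta\le C\eta L^{\beta'}$.

Telescope down from that scale and apply (S2) to each term. Since $\beta'<\beta+\tau$, this yields $u_L\in U$ with
$$\|h_L-u_L\|_{3L}\le C\eta L^{\beta'}.$$
Since $f$ is an eigenvector, Lemma 1 gives $|G(h_1,u)|\le C\eta\|u\|_2$ for $u\in U$. Hence $\|u_1\|_3\le C\eta$. Now telescope upward, applying (S1) to the differences $u_{2L}-u_L$. Since $\beta'>\beta$, we obtain
$$\|h_L\|_{3L}\le C\eta L^{\beta'}.\tag{8}$$

Lemma 1 now gives
$$A_L(f)=tG_L(f)+G_L(h_L,f)+O(\epsilon_LL^\beta)\le C(t+\eta)L^{2\beta+\tau}.$$
This bound extends to nondyadic $L\le T/100$ by comparison with a larger dyadic scale. For $L\ge T/100$ it follows from $A_L(f)\le CL^{2\beta}$. Thus $\bar A\le C(t+w+\sqrt{w\bar A})$, and so
$$\bar A\le C(t+w),\qquad\eta\le C\sqrt{w(t+w)}.$$

Part (c) follows from (8) with $L=1$. So does the identity
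$$tG(f,h)=A_1(f,h)+O(\eta\|h\|_2).$$
As $|A_1(f,h)|\le\sqrt{tA_1(h)}$, we get $(t+w)G(f,h)^2\le C(A_1(h)+w\|h\|_2^2)$. Summing over the basis proves (b).

Since $A_L\ge0$ and $\dim U\le m$, we also have $A_L(f)\le CL^{3\beta}\hat A(f)$ for every $f\in U$ and $1\le L\le T/2$. Let $q_L$ be the harmonic replacement of $|\nabla f|^2$ on $B_L$. By (2),
$$\operatorname{avg}_{B_L}\big||\nabla f|^2-q_L\big|\le CL^{3\beta}\hat A(f).$$
For $L$ comparable to $T$, the same quantity bounds $|q_L|$, by (S1). Telescoping down with (F1) gives $\|q_L\|_{L/2}\le CL^{3\beta-1}\hat A(f)$. So the mean oscillation of $|\nabla f|^2$ on $B_{L/2}$ is at most $CL^{3\beta}\hat A(f)$. Summing these oscillations over dyadic scales finishes (a). ∎

**Lemma 5 (comparison of frames).** *Primes refer to the second frame.*

*(a) Let $(U,x,r,w)$ and $(U,y,Lr,w')$ be frames with $1\le L\le1/w$, $d(x,y)\le Lr$ and $w'\le L^\sigma w$. Then on $U$,*
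$$\hat A'\le CL^{3\beta}\hat A,\qquad\pm(G'-G)\le CL^{3\beta}\hat A,\qquad a'(e)+\big||e|'^2-|e|^2\big|\le CL\,a(e).$$

*(b) Let $(U,x,r,w)$ and $(U',x,r,w)$ be frames. Let $e$ be a functional on harmonic functions with $|e(h)|\le\|h\|_{2r}$. Then*
$$|e|'^2\le|e|^2+Ca'(e)+Cw.$$
*If $\beta\le\beta'$, then also $a(e)\le Ca'(e)+Cw$.*

*Proof.* (a) The first two bounds follow from Proposition 4(a). Also $G\le CG'$ by (S1). Write $e=G(h,\cdot)=G'(h',\cdot)$. The identity $G'(h'-h)=(G-G')(h,h'-h)$ gives $G(h'-h)\le CL^{6\beta}a(e)$. Hence $\hat A(h')\le CL^{6\beta}a(e)$. The last bound now follows from
$$a'(e)=\hat A'(h'),\qquad |e|^2-|e|'^2=(G'-G)(h,h'),\qquad 9\beta<1.$$

(b) Take $r=1$ and suppose first that $\beta\le\beta'$. By (S1) for $U$ and (S2) for $U'$, every $f\in U$ has $\operatorname{dist}_2(f,U')\le Cw\|f\|_2$. So if $h\in U'$ represents $e$ on $U'$, then
$$|e|^2=G(\pi h)+O(w),\qquad a(e)=\hat A(\pi h)+O(w).\tag{9}$$
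Proposition 4(b) gives $\hat A(\pi h)\le Ca'(e)$, which proves the bound on $a(e)$.

Put $g=h-\pi h$. For fixed $L$, Proposition 4(a), applied to $h$ and to $\pi h$, and (7) give $G_L(g)\le G(g)+C_La'(e)$. Since $g$ is $G$-orthogonal to $U$, (S2) gives $G(g)\le CL^{-2\beta}G_L(g)$. Taking $L$ large yields $G(g)\le Ca'(e)$. With (9), this is the bound on $|e|'$.

If $\beta>\beta'$, then (9) with the roles exchanged gives $|e|'^2\le|e|^2+Cw$. ∎

**Lemma 6 (two points).** *Let $(U,y,r,w)$ and $(U,z,r,w)$ be frames with $d(y,z)\le r/2$, and let $e(f)=f(z)-f(y)$. In either frame,*
$$a(e)\le Cwr^2,\qquad|e|^2=d(y,z)^2+o(1)r^2\quad\text{uniformly as }w\to0.$$

*Proof.* Take $r=1$, and indicate centers by superscripts. Put $\ell=\rho_y-\rho_z$ and $h=b_y-b_z$. The function $h$ is harmonic, and $A_1^y(h)\le Cw$ by (3). By Proposition 4(b) and Lemma 5(a), the functional $e'=G^y(h,\cdot)$ satisfies $a(e')\le Cw$ in both frames.

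Let $f_i,t_i$ belong to the frame at $z$. By (3), (6) and Proposition 4(c),
$$e'(f_i)=M_1^z\partial_zf_i-M_1^y\partial_zf_i+O(w)=(1+t_i)e(f_i)+O(\sqrt w).$$
Therefore $a(e)\le Cw$ and $|e-e'|\le C\sqrt w$.

It remains to compute $|e'|^2=G^y(\pi h)$. Fix a large $L$, and let $\ell_L$ be the harmonic replacement of $\ell$ on $B_L(y)$. Since $|\ell|\le CL$ there, $\|\ell_L\|_{L/2}\le C$. By (2) and (3), $\|\ell_L-h\|_2\le C_Lw$. Thus (S2) gives $\operatorname{dist}_2(h,U)\le CL^{-\beta}+C_Lw$, and so
$$|e'|^2=M_1^y|\nabla\ell|^2+o(1).$$
Now $|\nabla\ell|^2=2\partial_y\ell-2\ell$ and $M_1^y\partial_y\ell=O(w)$. Integrating (5) from $s$ to $1$ gives $|M_1^y\ell-\ell(y)|\le Cs+C_sw$. Finally, $-2\ell(y)=d(y,z)^2$. ∎

From now on $r_j=\lambda^j$, where $0<\lambda\le10^{-4}$.

**Lemma 7 (Bessel inequality).** *Let $(U_j,x,r_j,w_j)$, $0\le j\le J$, be any frames with $\sum w_j\le\delta$, where $\delta$ is small in terms of $n$ and $\lambda$. If $|e(h)|\le\|h\|_{x,r_J}$ for harmonic $h$, then $\sum_ja_j(e)\le C$. The constant $C$ does not depend on $\lambda$.*

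*Proof.* Write $a_j=a_j(e)$. In the $j$-th frame put $g_j=\sum_i(t_i+w_j)e(f_i)f_i$. Then $e(g_j)=a_j$ and $\|g_j\|_{2r_j}^2\le Ca_j$. By Proposition 4(b),
$$|G_{r_j}(g_j,h)|^2\le Ca_j\big(A_{r_j}(h)+w_j\|h\|_{2r_j}^2\big).$$
Integrating (7) gives
$$G_{r_j}(h)+cA_{r_j}(h)\le G_{r_{j-1}}(h)+C_\lambda w_j\|h\|^2_{2r_{j-1}}.$$
For $H_j=g_0+\dots+g_j$, these two inequalities imply
$$G_{r_j}(H_j)\le G_{r_{j-1}}(H_{j-1})+Ca_j+C_\lambda w_j\|H_{j-1}\|_{2r_{j-1}}^2.$$
Let $Y=\max_jG_{r_j}(H_j)$ and $\Sigma=\sum a_j$. Since $\|H_j\|_{2r_j}\le\|H_{j-1}\|_{r_{j-1}}+C\sqrt{a_j}$, summation gives $Y\le C\Sigma+C_\lambda\delta(Y+\Sigma)$. Hence $Y\le C\Sigma$. Finally, $\Sigma=e(H_J)\le C\sqrt Y\le C\sqrt\Sigma$. ∎

## 4. The construction

Let $E$ be a finite set of diameter at most $\lambda$, and let $E=E_0\supset E_1\supset\cdots$ be subsets that are eventually empty. Suppose weights $w_j(x)$ are given for $x\in E_j$, with
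$$w_j(x)\ge w_x(r_j),\qquad w_{j-1}(x)\le\lambda^{-\sigma}w_j(x),\qquad\sum_{j:\,x\in E_j}w_j(x)\le\delta.$$
We choose $\lambda$ small first, and then $\delta$ much smaller.

Take a maximal $r_j/100$-separated set $\{z_P\}\subset E_j$. The sets $P=E_j\cap B_{r_j/10}(z_P)$ are the **cells of level $j$**. Each meets at most $C$ others of its level, and there is one cell of level $0$.

Let $x_P$ minimize $w_j$ on $P$, and put $w_P=w_j(x_P)$. Lemma 3(a), applied at $(x_P,r_j,w_P)$, gives spaces $U_P$ and $U_P^+$ with exponents in $I^-$ and $I^+$ respectively. In the frame $(U_P,x_P,r_j,w_P)$ define
$$u_P=(f_i)_i,\qquad\ell_P=\big(\sqrt{t_i+w_P}\,(f_i-f_i(x_P))\big)_i,\qquad\phi_P=\chi\big(|u_P-u_P(z_P)|/r_j\big).$$
Here $\chi$ is smooth, $0\le\chi\le1$, $\chi=1$ on $[0,0.02]$, and $\chi=0$ on $[0.03,\infty)$.

The product $\phi_P\ell_P$ is a smooth function of $u_P$, with second derivatives $O(1/r_j)$. Its linearization at $x\in P$ is, modulo constants, the harmonic map
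$$\xi_P^x=\phi_P(x)\,\ell_P+\ell_P(x)\,\dot\phi_P^x,$$
where $\dot\phi_P^x\in U_P$ is the linearization of $\phi_P$. For $x\notin P$, set $\phi_P(x)=0$ and $\xi_P^x=0$.

Let $u_0$ be the map $u_P$ of level $0$, regarded as a map into $\mathbb R^N$. Given linear maps $n_P:\mathbb R^{\dim U_P}\to\mathbb R^N$, define
$$F(x)=u_0(x)+\sum_{\mathrm{level}(P)\ge1}\phi_P(x)\,n_P\ell_P(x),\qquad D_j^x=u_0+\sum_{1\le\mathrm{level}(P)\le j}n_P\xi_P^x.\tag{10}$$

**Lemma 8.** *Let $x$ lie in a cell $P$ of level $j\ge1$, and put $w=w_j(x)$. Let $|\cdot|$ and $a$ refer to the frame $(U_P,x,r_j,w)$.*

*(a) $|\ell_P(x)|\le Cr_j\sqrt w$. Hence $\|\xi_P^x-\phi_P(x)\ell_P\|_{x,2r_j}\le C\sqrt w$.*

*(b) Some cell $P'$ of level $j$ has $\phi_{P'}(x)=1$ and $\xi_{P'}^x=\ell_{P'}$.*

*(c) $|e(\ell_P)|^2\le Ca(e)$ and $a(e)\le C|e(\ell_P)|^2+Cw|e|^2$.*

*(d) Let $Q$ be a cell of level $i$ with $1\le i<j$, let $L=r_i/r_j$, and let $y=x_P$. Then $\xi_Q^x=\xi_Q^y=0$ unless $x,y\in Q$. If $x,y\in Q$ and $|e(f)|\le\|f\|_{x,r_j}$ on $U_Q$, then*
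$$|e(\xi_Q^x-\xi_Q^y)|\le C\min\big\{L^{-1},\ L^{-1}|e(\ell_Q)|+L^{-1/2}\sqrt w\big\}.$$

*Proof.* Parts (a) and (b) follow from Lemma 6, and (c) from Lemma 5(a). Lemma 6 also shows that $\phi_Q$ and $\xi_Q$ vanish at points at distance at least $r_i/20$ from $z_Q$. This gives the first assertion of (d).

Let $x,y\in Q$. We claim that
$$|\ell_Q(x)-\ell_Q(y)|\le Cr_j\min\{1,\sqrt{Lw}\}.$$
The first bound is the gradient bound, so assume $L\le1/w$. Consider the functional $f\mapsto(f(x)-f(y))/r_j$. By Lemma 6, its $a$-value in the frame $(U_P^+,y,r_j,w)$ is at most $Cw$. By Lemma 5(a), its $a$-value in $(U_P^+,x_Q,r_i,L^\sigma w)$ is at most $CLw$. By Lemma 5(b), the same holds with $U_Q$ in place of $U_P^+$. This proves the claim.

Now write
$$\xi_Q^x-\xi_Q^y=(\phi_Q(x)-\phi_Q(y))\ell_Q+\ell_Q(x)(\dot\phi_Q^x-\dot\phi_Q^y)+(\ell_Q(x)-\ell_Q(y))\dot\phi_Q^y.$$
After applying $e$, the three terms are bounded by $CL^{-1}|e(\ell_Q)|$, $CL^{-1}\sqrt{w_i(x)}$ and $CL^{-1}\min\{1,\sqrt{Lw}\}$. ∎

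The maps $D_J^x$ control actual differences of $F$. Let $x,y\in E_J$, with $r_{J+2}<d\le r_{J+1}$ for $d=d(x,y)$. Put $e(h)=(h(x)-h(y))/d$, so that $|e(h)|\le\|h\|_{x,r_J}$. Then
$$\Big|\frac{F(x)-F(y)}d-e(D_J^x)\Big|\le C\lambda\max_P\|n_P\|,\qquad|e|=1+o(1)\ \text{ as }\delta\to0.\tag{11}$$
Here $|e|$ is taken in any frame $(U_P,x,r_J,w_J(x))$ with $P\ni x$ of level $J$. The second statement is Lemma 6. For the first, Taylor's formula bounds the contribution of levels $i\le J$ by $C\sum d/r_i\le C\lambda$. By Lemma 8(a), the later levels contribute at most $C\sqrt\delta\,r_{J+1}/d\le C\lambda$. Both bounds carry the factor $\max\|n_P\|$.

## 5. Proof of Theorem A

We first embed sets on which the volume ratio is almost constant.

**Proposition 9.** *There are $\lambda,\eta,N,C$, depending only on $n$, with the following property. Let $E$ be finite, with $\operatorname{diam}E\le\lambda R$ and $\kappa R^2\le\eta^3$. Suppose radii $0<s_x\le R$ satisfy*
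$$\Theta_x(R/\eta)-\Theta_x(\eta s_x)\le4\eta,\qquad d(x,y)\ge\max\{s_x,s_y\}\quad(x\ne y\in E).$$
*Then $E$ embeds in $\mathbb R^N$ with distortion at most $C$.*

*Proof.* Take $R=1$, $E_j=\{x:s_x\le r_j\}$ and $w_j(x)=w_x(r_j)$. By (1), Section 4 applies with $\delta=C\eta^\sigma$.

**Choice of $n_P$.** We proceed by levels. Let $P$ have level $j$, and put $y=x_P$. For each component of $D_{j-1}^y$, choose a best approximation from $U_P^+$ in the norm $\|\cdot\|_{y,2r_j}$. The resulting map $D_P^+$ takes values, modulo constants, in a subspace $V_P\subset\mathbb R^N$ of dimension at most $m$.

Choose $n_P$ isometric, with range orthogonal to $V_P$ and to the ranges already chosen for cells of level $j$ that meet $P$. This is possible with $N=N(n)$.

Let $K$ be the maximum of $\|\zeta\cdot D_j^x\|_{x,r_j}$ over all $j$, all $x\in E_j$ and all unit vectors $\zeta$. It is finite.

**Step 1. Each component of $D_{j-1}^y-D_P^+$ has $\|\cdot\|_{y,2r_j}$-norm at most $C(1+K)w_P$.**

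Put $S=r_jw_P^{-1/\tau}$. The terms of $D_{j-1}^y$ from levels with $r_i\ge S$, if there are any, sum to some $D_k^y$. By (S2), its components lie within $CKw_P$ of $U_P^+$.

Consider a term from a level $i$ with $r_i<S$. Then $w_i(y)\le w_P^{1/2}$, so (S1) applies to it at $y$ on $[r_i,S]$. Its exponent is smaller than the exponent $\beta^+$ of $U_P^+$. Its distance from $U_P^+$ is therefore at most
$$C(r_j/S)^{\beta^++\tau}(S/r_i)^{\beta^+}=Cw_P(r_j/r_i)^{\beta^+}.$$
These bounds sum to $Cw_P$.

**Step 2. The terms of (10) are almost orthogonal.**

Fix $x\in E_J$ and a functional with $|e(h)|\le\|h\|_{x,r_J}$. Sums below run over cells containing $x$, of levels $1,\dots,J$. Let $p_i$ be the largest $|e(\ell_Q)|$ among these cells of level $i$. By Lemmas 7 and 8, $\sum p_i^2\le C$ and
$$\Sigma:=|e(u_0)|^2+\sum_P|e(\xi_P^x)|^2\le C.$$
For $P$ of level $j$, we have $n_P^Te(D_P^+)=0$ and $w_P\le w_j(x)$. Step 1 and Lemma 8(d) give
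$$|n_P^Te(D_{j-1}^x)|\le C\sum_{1\le i<j}\lambda^{j-i}p_i+C(1+K)\sqrt{w_j(x)}.$$
By Young's convolution inequality, the squares of these quantities sum to at most $C\lambda^2+C(1+K)^2\delta$.

Expand $|e(D_J^x)|^2$ one level at a time. Terms of the same level are orthogonal, so
$$\big||e(D_J^x)|^2-\Sigma\big|\le\tfrac12\Sigma+C\lambda^2+C(1+K)^2\delta.\tag{12}$$
Taking the supremum over $e$, $x$ and $J$ gives $K^2\le C+C(1+K)^2\delta$. Hence $K\le C$.

**Step 3. The bi-Lipschitz bounds.**

Let $x\ne y$ in $E$, and choose $J$ with $r_{J+2}<d(x,y)\le r_{J+1}$. Then $x,y\in E_J$. Let $e$ be as in (11). For $1\le j\le J$ choose $P_j$ as in Lemma 8(b), and let $P_0=E$. Let $|e|_j$ refer to $(U_{P_j},x,r_j,w_j(x))$.

Use Lemma 5(a) to pass from scale $r_j$ to $r_{j-1}$, and Lemma 5(b) to pass from $U_{P_j}$ to $U_{P_{j-1}}$. With Lemma 8(c), this gives
$$|e|_j^2\le|e|_{j-1}^2+C\lambda^{-1}\big(|e(\ell_{P_j})|^2+w_j(x)\big).$$
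Since $|e|_0\le C|e(u_0)|$, summation yields $\frac12\le|e|_J^2\le C\lambda^{-1}(\Sigma+\delta)$. So $\Sigma\ge c\lambda$.

For small $\lambda$, and then small $\delta$, (12) gives $c\sqrt\lambda\le|e(D_J^x)|\le C$. The error in (11) is only $C\lambda$, so $F$ is bi-Lipschitz. ∎

**Proof of Theorem A.** Constants may now depend on $\kappa$. By a diagonal argument, it suffices to embed each finite set $S\subset B=B_1(p)$ with uniform bounds.

Fix $r_*\le1$ with $\kappa r_*^2\le\eta^3$. By Bishop–Gromov, $0\le\Theta_x(r)\le CH$ for $x\in B$ and $r\le r_*$. There is also a constant $L\geq 1$ such that $|\Theta_x(r)-\Theta_y(r)|\le\eta/2$ whenever $r\le r_*$ and $d(x,y)\le r/L$.

For integers $1\le k\le CH/\eta+2$, define the $L$-Lipschitz functions
$$R_k(x)=\inf_{y\in B}\Big(\sup\{r\le r_*:\Theta_y(r)\le k\eta\}+L\,d(x,y)\Big),$$
with $\sup\emptyset=0$. For $0<r\le r_*$ they satisfy
$$\Theta_x(r)\le(k-1)\eta\ \Longrightarrow\ r\le R_k(x)\ \Longrightarrow\ \Theta_x(r)\le k\eta.\tag{13}$$

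Fix $\alpha\le1/(100L)$. By Vitali's lemma and doubling, $\{R_k>0\}$ is covered by balls $B_{\alpha R_k(z)}(z)$ that split into $C_\alpha$ families, each with disjoint fourfold enlargements. Within one family, a sum of $C$-Lipschitz maps supported in these enlargements is $2C$-Lipschitz. We use three kinds of coordinates. In the first two, each $k$ and each family contributes one such sum.

1. Take $\alpha=\alpha_1=\min\{1/(100L),\lambda\eta/8\}$. For a ball of the cover, put $R=\eta R_k(z)/2$. By (13), every point $x\in S$ in the doubled ball has $\Theta_x(R/\eta)\le k\eta$. Call such a point a *candidate* if $\Theta_x(\eta s)\ge(k-4)\eta$ for some $s\in[s_0,R]$, and let $s_x$ be the least such $s$. Here $s_0>0$ is negligible compared with all distances in $S$.

   Go through the candidates in increasing order of $s_x$, keeping $x$ if it is at distance at least $s_x$ from all points already kept. Proposition 9 applies to the kept points. Extend the resulting map by McShane's theorem, subtract a constant, and cut off outside the doubled ball. This gives a $C$-Lipschitz map $F$ such that all candidates satisfy
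   $$|F(x)-F(y)|\ge c\,d(x,y)-C(s_x+s_y).$$

2. Fix a large constant $T$ and take $\alpha=\alpha_2=1/(100LT)$. Use the functions $(2\alpha_2R_k(z)-d(z,\cdot))_+$.

3. Use the distances to the points of an $r_*/(10T)$-net of $B$.

Altogether there are at most $CH$ coordinates, each $C$-Lipschitz. It remains to show that they separate each pair $x,y\in S$ by at least $cd$, where $d=d(x,y)$. If $d\ge r_*/T$, the third kind does so.

Otherwise choose $k$ with $(k-2)\eta\le\Theta_x(Td)<(k-1)\eta$. By (13), $R_k(x)\ge Td$.

Suppose $\Theta_x(d/T)$ and $\Theta_y(d/T)$ are both at least $(k-4)\eta$. For large $T$, both points are then candidates for one ball, with $s_x,s_y\le d/(T\eta)$. The first kind separates them.

In the remaining case, some $x'\in\{x,y\}$ has $\Theta_{x'}(d/T)<(k-4)\eta$. Also $\Theta_{x'}(Td)>(k-3)\eta$, provided $T\ge L$. By (13), $d/T\le R_{k-3}(x')<Td$. A function of the second kind is then at least $\alpha_2d/(2T)$ at $x'$ and vanishes at the other point. To keep this separation after summing, we subdivide the families of the second kind so that distinct centers $z,z'$ in one family satisfy the following: if $R_k(z)/R_k(z')\in[T^{-4},T^4]$, then $d(z,z')>T^{6}R_k(z)$. By doubling, this multiplies the number of families by a constant. Now $R_{k-3}<Td$ at both $x$ and $y$, since $\Theta_x(Td),\Theta_y(Td)>(k-3)\eta$. So any other function of the same family that is nonzero at the other point has $R_{k-3}(z')\le T^{-4}R_{k-3}(z)$, and its value there is negligible. The sum therefore separates the pair. ∎

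## 6. Proof of Theorem B

We use (10) with $N=n$. There is now no room for orthogonal corrections, so we choose $n_P$ to push the Gram matrix back toward the identity.

Let $\varepsilon\le1/4$, and rescale so that $\delta_0r=\lambda/2$. Let $E\subset B_{\lambda/2}(p)$ be finite, and take $E_j=E$ until $r_j$ is smaller than all distances in $E$. Put
$$w_j(x)=w_x(r_j)+\delta_1r_j^\sigma.$$
We fix $\lambda$, then a large constant $\Lambda$, then a small $\delta_1$, and finally $\delta_0$. The symbol $o(1)$ denotes quantities that the last two choices make arbitrarily small. By (1) and volume rigidity, $\sum_jw_j(x)=o(1)$.

Lemma 3(b), with $R=\delta_1^{-2/\tau}$, gives one $n$-dimensional space $U$ that serves as every $U_P$. Indeed, each frame we use has a scale $r_j$ and a weight at least $\delta_1r_j^\sigma$, so its range of scales ends below $R$.

Write $G_j,\hat A_j$ for the forms of $(U,x,r_j,w_j(x))$, and $G_P,\hat A_P$ for those of $(U,x_P,r_j,w_P)$. We have $\hat A_j\le o(1)G_j$. So $\ell_P$ and $\xi_P^x$ have norm $o(1)$ at their own scale.

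Let $S_j^x=G_j(D_j^x,D_j^x)-I$, a symmetric $n\times n$ matrix. For $h\in U$ put $c_P(h)=G_P(\ell_P,h)\in\mathbb R^n$, so that $|c_P(h)|^2=\hat A_P(h)$. For $P$ of level $j$, with $y=x_P$, define $n_P$ by
$$n_P^T\zeta=-\Lambda\,c_P\big((S_{j-1}^y\zeta)\cdot D_{j-1}^y\big),\qquad\zeta\in\mathbb R^n.$$
We prove by induction on $j$ that, for a constant $K=K(n,\lambda,\Lambda)$,
$$\|S_j^x\|\le\varepsilon_j(x):=\varepsilon+K\sum_{i\le j}w_i(x)\le2\varepsilon.\tag{14}$$
For $j=0$ this follows from Lemma 5(a). Assume (14) at all points for the levels below $j$. Then $\|n_P\|=o(1)$ for all cells of level at most $j$.

Fix $x$, a unit vector $\zeta$, and a number $s\in[-1,1]$. Put
$$h_i=\zeta\cdot D_{i-1}^x,\qquad\omega_i=\hat A_i(h_i)^{1/2}+|(S_{i-1}^x-s)\zeta|.$$

**Claim.** For $1\le i\le j$ and every cell $P\ni x$ of level $i$,
$$n_P^T\zeta=-\Lambda s\,c_P(h_i)+o(1)\omega_i,\quad\text{and hence}\quad|n_P^T\zeta|\le C\Lambda\omega_i.\tag{15}$$
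Moreover, $\omega_i\le\lambda^{-1/2}\omega_{i+1}$ for $i<j$.

We prove the claim by induction on $i$. Let $e=G_i(h_i,\cdot)$, so that $a_i(e)\le\omega_i^2$ and $\sqrt{w_i(x)}\le C_\lambda\omega_i$. Write $D=D_{i-1}^x$ and $y=x_P$. Let $(D',S')$ be either $(D_{i-1}^y,S_{i-1}^y)$ or $(D_i^x,S_i^x)$.

By Lemma 5(a), the inner products defining $S'$ and $S_{i-1}^x$ differ from $G_i$ by forms bounded by $C_\lambda\hat A_i$. Bilinearity therefore gives
$$|(S'-S_{i-1}^x)\zeta|\le C_\lambda\|\zeta\cdot(D'-D)\|_{x,r_i}+|e(D'-D)|+o(1)\omega_i.\tag{16}$$

Take the first pair. By Lemma 8(d) and the claim at earlier levels,
$$\|\zeta\cdot(D'-D)\|_{x,r_i}\le C\Lambda\sum_{k<i}\lambda^{i-k}\omega_k\le C\Lambda\omega_i.$$
Let $Q\ni x$ have level $k<i$, and put $L=r_k/r_i$. Then $|e(\ell_Q)|^2\le CL\,a_i(e)$. This is Lemma 5(a) if $L\le1/w_i(x)$, and it follows from $a_i(e)\ge w_i(x)|e|^2$ otherwise. So Lemma 8(d) gives $|e(D'-D)|\le C_\lambda\omega_i$. By (16),
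$$(S_{i-1}^y\zeta)\cdot D_{i-1}^y=sh_i+O_{\lambda,\Lambda}(\omega_i).$$
Since $c_P$ has norm $o(1)$, (15) follows.

Take the second pair. By (15) and Lemma 8(a),(c), both $\|h_{i+1}-h_i\|_{x,r_i}$ and $|e(D'-D)|$ are $o(1)\omega_i$. For $i<j$, (16) and Lemma 5(a) then give
$$(1-o(1))\,\omega_i\le\hat A_i(h_{i+1})^{1/2}+|(S_i^x-s)\zeta|\le C\lambda^{-3\beta/2}\omega_{i+1}.$$
For small $\lambda$ this proves the claim.

Now take $s=\pm\varepsilon_{j-1}(x)$, and write $h=h_j$, $\omega=\omega_j$, $w=w_j(x)$. By Lemmas 5(a) and 8(a),
$$G_j(\xi_P^x,h)=\phi_P(x)c_P(h)+o(1)\omega+O(\sqrt w).$$
Expand $G_j(h_{j+1})-G_{j-1}(h)$ using (15). This gives
$$\pm\langle(S_j^x-S_{j-1}^x)\zeta,\zeta\rangle\le C_\lambda\hat A_j(h)-2\Lambda\varepsilon\sum_P\phi_P(x)\hat A_P(h)+C\Lambda\sqrt w\,\omega+o(1)\omega^2,$$
where the sum is over cells of level $j$. By Lemmas 8(b) and 5(a), that sum is at least $c\hat A_j(h)-Cw$.

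Choose $\Lambda$ with $2c\Lambda\varepsilon\ge C_\lambda+1$. For a suitable $K$, the right side is then at most
$$-\hat A_j(h)+\tfrac12\omega^2+Kw\le|(S_{j-1}^x-s)\zeta|^2+Kw.$$
Since $0\le\varepsilon_{j-1}(x)\mp S_{j-1}^x\le I$, we have
$$|(S_{j-1}^x-s)\zeta|^2\le\varepsilon_{j-1}(x)\mp\langle S_{j-1}^x\zeta,\zeta\rangle.$$
Thus $\pm\langle S_j^x\zeta,\zeta\rangle\le\varepsilon_{j-1}(x)+Kw$, which is (14).

By (14), the components of $D_J^x$ form a basis of $U$ whose Gram matrix is within $2\varepsilon$ of $I$. So (11) gives
$$|F(x)-F(y)|=(1+O(\varepsilon)+o(1))\,d(x,y)\qquad(x,y\in E).$$
A diagonal argument gives such a map on all of $B_{\lambda/2}(p)$. This ball is a topological $n$-manifold [CC2, KM], so its image is open by invariance of domain. ∎

**Proof of the Corollary.** Rescale $X_i$ and $M$ by factors tending to infinity so slowly that there are still $o(1)$-isometries $\varphi_i:X_i\to M_i$. Call a map from a subset of $M_i$ to $X_i$ *good* if it is $(1+o(1))$-bi-Lipschitz and its composition with $\varphi_i$ is within $o(1)$ of the identity. We identify bounded balls of $M_i$ with Euclidean balls by normal coordinates.

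By volume convergence and Theorem B, every ball $B_{100}(z)\subset M_i$ carries a good map $F_z$: take an inverse chart and precompose with a Euclidean isometry. Its image contains $\varphi_i^{-1}(B_{90}(z))$.

Cover $M_i$ by unit balls, split into $C(n)$ families with $300$-separated centers. Suppose $F$ is good on the $t$-neighborhood $N_t$ of the union of the first few families, where $t\le1$ is fixed. For $B_1(z)$ in the next family, put $h=F_z^{-1}F$ on $N_t\cap B_{80}(z)$. With $\varrho=\operatorname{dist}(\cdot,N_{t/2})/10$ and an even mollifier $\chi$ supported in the unit ball, define
$$\tilde h(y)=\int h(y+\varrho(y)v)\chi(v)\,dv\qquad\text{on }N_{0.9t}\cap B_{70}(z).$$

By compactness, $h$ is within $o(1)\varrho(y)$ of a Euclidean isometry $I_y$ on $B_{2\varrho(y)}(y)$. Hence $|\tilde h-h|\le o(1)\varrho$, and $\tilde h-I_y$ is $o(1)$-Lipschitz on $B_{\varrho(y)/2}(y)$. These two estimates treat distant and nearby pairs respectively, and show that $\tilde h$ is $(1+o(1))$-bi-Lipschitz.

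Outside $N_{0.6t}$ we may take $I_y=\mathrm{id}$. A cutoff therefore changes $\tilde h$ into the identity outside $N_{0.8t}$ while preserving the bi-Lipschitz bound. Using $F_z\tilde h$ on $B_2(z)$ and $F$ on $N_{t/2}$, we obtain a good map that also covers the next family, with $t$ halved.

After $C(n)$ steps we have a good map $M_i\to X_i$. It is onto by invariance of domain. ∎

## 7. Proof of Theorem C

We use a warped product of the type constructed by Wei [W]. Let $\mathbb H$ be the Heisenberg group, with left-invariant forms $dx$, $dy$, $dz-x\,dy$. On $\mathbb R^{p+1}\times\mathbb H$ take the complete smooth metric
$$dr^2+f^2g_{S^p}+h^2(dx^2+dy^2)+k^2(dz-x\,dy)^2,$$
where
$$q=1+r^2,\quad s=1+\log q,\quad f=rq^{-1/4},\quad h=e^{1/s},\quad k=q^{-1/2}s^{-1}.$$
The Ricci tensor is diagonal. Its radial, spherical, horizontal and central eigenvalues are, in that order,
$$-p\frac{f''}f-2\frac{h''}h-\frac{k''}k,\qquad-\frac{f''}f+(p-1)\frac{1-f'^2}{f^2}-\frac{f'}f\Big(2\frac{h'}h+\frac{k'}k\Big),$$
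$$-\frac{k^2}{2h^4}-\frac{h''}h-\frac{h'}h\Big(\frac{h'}h+\frac{k'}k+p\frac{f'}f\Big),\qquad\frac{k^2}{2h^4}-\frac{k''}k-\frac{k'}k\Big(2\frac{h'}h+p\frac{f'}f\Big).$$
Direct differentiation gives
$$0<f'\le1,\quad\frac{f'}f\ge\frac1{2r},\quad-\frac{f''}f\ge\frac1{4q},\quad-\frac{h'}h=\frac{2r}{qs^2},\quad\frac rq\le-\frac{k'}k\le\frac{3r}q.$$
Also $|h''/h|+k^2/h^4\le C/(qs^2)$ and $|k''/k|\le C/q$, with $C$ absolute. The four eigenvalues are therefore at least
$$\frac{p/4-C}q,\qquad\frac1{4q},\qquad\frac{p-C}{qs^2},\qquad\frac{p/2-C}q.$$
They are positive for large $p$.

The integer Heisenberg group $\Gamma$, with generators $a,b$ and commutator $c$, acts by isometries. Identify it with its orbit in $\{r=0\}$. A path of length $L$ from $1$ to $c^j$ stays in $\{r\le L\}$. Since $h\ge1$ and $k$ is decreasing,
$$j\le\int|dz-x\,dy|+\int|x|\,|dy|\le\frac L{k(L)}+L^2\le C(2+L)^2\log(2+L).$$
Thus $d(g,gc^j)^2\ge j/(C\log j)$ for all $g\in\Gamma$ and all large $j$.

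Lafforgue and Naor [LN] proved that every map $F$ from $\Gamma$ to Hilbert space satisfies
$$\sum_{j=1}^{R^2}\sum_{g\in\Gamma_R}\frac{|F(gc^j)-F(g)|^2}{j^2}\le C\sum_{g\in\Gamma_{21R}}\big(|F(ga)-F(g)|^2+|F(gb)-F(g)|^2\big),$$
where $\Gamma_R$ is the word ball of radius $R$. Since $|\Gamma_{21R}|\le C|\Gamma_R|$, a bi-Lipschitz $F$ would force $\sum_{j\ge2}1/(j\log j)<\infty$, which is false. ∎

## References

- [AH] L. Ambrosio, S. Honda, *Local spectral convergence in RCD\*(K,N) spaces*, Nonlinear Anal. 177 (2018).
- [CC1] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).
- [CC2] J. Cheeger, T. Colding, *On the structure of spaces with Ricci curvature bounded below I*, J. Differential Geom. 46 (1997).
- [CJN] J. Cheeger, W. Jiang, A. Naber, *Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below*, Ann. of Math. 193 (2021).
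- [CN] T. Colding, A. Naber, *Lower Ricci curvature, branching, and bi-Lipschitz structure of uniform Reifenberg spaces*, arXiv:1111.2184.
- [D] Q. Deng, *Hölder continuity of tangent cones in RCD(K,N) spaces and applications to non-branching*, arXiv:2009.07956.
- [DG1] G. De Philippis, N. Gigli, *From volume cone to metric cone in the nonsmooth setting*, Geom. Funct. Anal. 26 (2016).
- [DG2] G. De Philippis, N. Gigli, *Non-collapsed spaces with Ricci curvature bounded from below*, J. Éc. polytech. Math. 5 (2018).
- [EB] S. Eriksson-Bique, *Quantitative bi-Lipschitz embeddings of bounded-curvature manifolds and orbifolds*, Geom. Topol. 22 (2018).
- [G1] N. Gigli, *On the differential structure of metric measure spaces and applications*, Mem. Amer. Math. Soc. 236 (2015).
- [G2] N. Gigli, *Nonsmooth differential geometry*, Mem. Amer. Math. Soc. 251 (2018).
- [Gr] M. Gromov, *Metric Structures for Riemannian and Non-Riemannian Spaces*, Birkhäuser, 1999.
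- [Ha] B.-X. Han, *Ricci tensor on RCD\*(K,N) spaces*, J. Geom. Anal. 28 (2018).
- [HS] S. Honda, Y. Sire, *Sobolev mappings between RCD spaces and applications to harmonic maps: a heat kernel approach*, arXiv:2105.08578.
- [Hu] X.-T. Huang, *On the asymptotic behavior of the dimension of spaces of harmonic functions with polynomial growth*, J. Reine Angew. Math. 762 (2020).
- [J] R. Jiang, *Cheeger-harmonic functions in metric measure spaces revisited*, J. Funct. Anal. 266 (2014).
- [JMS] P. Jones, M. Maggioni, R. Schul, *Universal local parametrizations via heat kernels and eigenfunctions of the Laplacian*, arXiv:0709.1975.
- [KM] V. Kapovitch, A. Mondino, *On the topology and the boundary of N-dimensional RCD(K,N) spaces*, Geom. Topol. 25 (2021).
- [LN] V. Lafforgue, A. Naor, *Vertical versus horizontal Poincaré inequalities on the Heisenberg group*, Israel J. Math. 203 (2014).
- [MN] A. Mondino, A. Naber, *Structure theory of metric measure spaces with lower Ricci curvature bounds*, J. Eur. Math. Soc. 21 (2019).
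- [O] OpenAI, *Bi-Lipschitz coordinates at regular points of noncollapsed RCD spaces*, preprint, September 2026, github.com/openai/math.
- [P] J. Portegies, *Embeddings of Riemannian manifolds with heat kernels and eigenfunctions*, Comm. Pure Appl. Math. 69 (2016).
- [W] G. Wei, *Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups*, Bull. Amer. Math. Soc. 19 (1988).
- [Z] V. Zolotov, *Bi-Lipschitz embeddings of SRA-free spaces into Euclidean spaces*, arXiv:1906.02477.
- [ZZ] H.-C. Zhang, X.-P. Zhu, *Local Li–Yau's estimates on RCD\*(K,N) metric measure spaces*, Calc. Var. Partial Differential Equations 55 (2016).
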